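\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\du}{\,{\rm d}\mu}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}
\newcommand{\HS}{{\rm HS}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}

\title[The remainder in Weyl's law on $RCD$ spaces]{The sharp remainder in Weyl's law on non-collapsed $RCD(K,N)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Weyl's law with a remainder estimate for the Dirichlet eigenvalues of every bounded open set in a non-collapsed $RCD(K,N)$ space. On a compact space without boundary the remainder is $O(\lambda^{(N-1)/2})$. This order is optimal, and the constant depends only on $K$, $N$ and bounds for the volume and the diameter.
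\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a closed Riemannian manifold $M$ of dimension $N$, the number $N_M(\lambda)$ of Laplace eigenvalues not exceeding $\lambda$ satisfies
\begin{equation}\label{e1.1}
N_M(\lambda)=\gamma_N\,{\rm vol}(M)\,\lambda^{N/2}+O(\lambda^{(N-1)/2}),\qquad \gamma_N:=\frac{\omega_N}{(2\pi)^N},
\end{equation}
where $\omega_N$ is the volume of the Euclidean unit ball. The leading term is Weyl's law. The remainder is due to Levitan, Avakumovi\'c and H\"ormander (see \cite{ava,hor}). Its microlocal proof has been extended to non-smooth coefficients \cite{zie,bi}, provided that their first derivatives have a suitable modulus of continuity.

The leading term is known to survive on singular spaces with Ricci curvature bounded from below. Let $(X,d,\mu)$ be an $RCD(K,N)$ space and let $\Omega\subset X$ be a bounded open set; we allow $\Omega=X$ if $X$ is compact. Write $0\ls\lambda_1\ls\lambda_2\ls\cdots$ for the Dirichlet eigenvalues of $\Omega$, and $N_\Omega(\lambda):=\#\{j:\lambda_j\ls\lambda\}$. After the work of Ding \cite{ding} on Ricci limits, Zhang and Zhu \cite[Theorem 1.1]{zz} proved that
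\begin{equation}\label{e1.2}
N_\Omega(\lambda)=\gamma_N\,\mathscr H^N(\Omega)\,\lambda^{N/2}+o(\lambda^{N/2})
\end{equation}
if $\mu\ll\mathscr H^N\ll\mu$ and $\Omega$ is a domain with ${\rm diam}\,\Omega<{\rm diam}\,X$. Independently, Ambrosio, Honda and Tewodrose \cite{aht} characterized the compact $RCD$ spaces on which the usual leading term is correct. It is always correct in essential dimension one \cite{iky}, but Dai, Honda, Pan and Wei \cite{dhpw} found collapsed spaces on which it is not. None of these results gives a rate in \eqref{e1.2}.

The purpose of this paper is to estimate the remainder, for the whole class of spaces in \cite[Theorem 1.1]{zz}. The $RCD^*$ condition used there is equivalent to the $RCD$ condition \cite{cm,li}. By a theorem of Brena, Gigli, Honda and Zhu \cite{bghz}, the hypothesis $\mu\ll\mathscr H^N$ forces $\mu$ to be a constant multiple of $\mathscr H^N$, and the constant does not affect the spectrum. So we assume that $\mu=\mathscr H^N$, that is, $X$ is \emph{non-collapsed} in the sense of \cite{dg}. Then $N$ is an integer. We may take $K\ls0$, and we leave aside the case $N=1$, where the spectrum is explicit.

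Let $v_K(r)$ be the volume of a ball of radius $r$ in the simply connected $N$-dimensional space form with Ricci curvature $K$. Given $\varepsilon_0\in(0,1)$, we define the \emph{regularity radius} at $x\in\Omega$ by
\[
\rho(x):=\sup\big\{r\in(0,1]:\ B_r(x)\subset\Omega,\ \ \mu(B_r(x))\gs(1-\varepsilon_0)v_K(r)\big\},
\]
with $\sup\varnothing=0$. Our main result is the following inequality.

\begin{thm}\label{thm1.1}
For $K\ls0$ and $N\gs2$ there are $\varepsilon_0\in(0,1)$ and $C>0$, depending only on $K$ and $N$, with the following property. If $(X,d,\mu)$ is a non-collapsed $RCD(K,N)$ space and $\Omega\subset X$ is bounded and open, then for all $\lambda\gs1$,
\begin{equation}\label{e1.3}
\big|N_\Omega(\lambda)-\gamma_N\,\mu(\Omega)\,\lambda^{N/2}\big|\ls C\int_\Omega\frac{{\rm d}\mu(x)}{\mu\big(B_{1/\sqrt\lambda}(x)\big)\big(1+\sqrt\lambda\,\rho(x)\big)}.
\end{equation}
\end{thm}

Since $\rho>0$ almost everywhere in $\Omega$, the Bishop--Gromov inequality and dominated convergence show that the right hand side is $o(\lambda^{N/2})$. Thus \eqref{e1.3} contains \eqref{e1.2}. It also yields explicit rates. Below, $\partial X$ is the boundary of $X$ in the sense of \cite{dg,bns} (see \S2.1).

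\begin{thm}\label{thm1.2}
Let $(X,d,\mu)$ be a non-collapsed $RCD(K,N)$ space with $N\gs2$, and let $\lambda\gs1$.
\begin{itemize}
\item[(i)] If $\partial X=\varnothing$, ${\rm diam}\,X\ls D$ and $\mu(X)\gs v_0>0$, then
\begin{equation}\label{e1.4}
\big|N_X(\lambda)-\gamma_N\,\mu(X)\,\lambda^{N/2}\big|\ls C_{K,N,D,v_0}\,\lambda^{(N-1)/2}.
\end{equation}
\item[(ii)] Let $\partial X$ be arbitrary, and let $\Omega\subset B_D(p)$ be open, where $\mu(B_1(p))\gs v_0>0$. Suppose that for some $\alpha\in(0,1]$ and $A\gs0$,
\[
\mu\big(\{x\in\Omega:\ d(x,X\backslash\Omega)<r\}\big)\ls Ar^\alpha,\qquad\forall\ r\in(0,1).
\]
Then, with $C=C_{K,N,D,v_0,A,\alpha}$,
\[
\big|N_\Omega(\lambda)-\gamma_N\,\mu(\Omega)\,\lambda^{N/2}\big|\ls
\begin{cases}
C\lambda^{(N-\alpha)/2}&{\rm if}\ \alpha<1,\\
C\lambda^{(N-1)/2}\log(1+\lambda)&{\rm if}\ \alpha=1.
\end{cases}
\]
\end{itemize}
\end{thm}

Part (i) covers closed manifolds with $Ric\gs K$ and their compact non-collapsed limits, which have no boundary by \cite{cc}. It also covers compact Alexandrov spaces without boundary, for example arbitrary closed convex hypersurfaces in $\mathbb R^{N+1}$. The singular set of such a space can be dense. To our knowledge, \eqref{e1.4} is new even for smooth manifolds, because its constant involves neither an upper curvature bound nor the injectivity radius. It locates every frequency up to a bounded error.

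\begin{cor}\label{cor1.3}
Under the assumptions of Theorem \ref{thm1.2}(i),
\[
\Big|\sqrt{\lambda_j}-2\pi\Big(\frac{j}{\omega_N\,\mu(X)}\Big)^{1/N}\Big|\ls C_{K,N,D,v_0},\qquad\forall\ j\gs1,
\]
and the multiplicity of $\lambda_j$ is at most $C_{K,N,D,v_0}\,j^{1-1/N}$.
\end{cor}

The proofs of \eqref{e1.2} use the heat trace. Even a power rate for the heat trace gives, in general, only a logarithmic gain for the counting function. The usual proof of \eqref{e1.1} uses a parametrix for the wave equation, which is not available here. We work instead with sum rules for harmonic coordinates. They compare $N_\Omega(\lambda)$ with $N_\Omega(4\lambda)$, up to the commutator of a spectral projection with a vector field. To bound this commutator we have only integral bounds on the Hessians of the coordinates, and eigenfunctions might concentrate where these Hessians are large. A pointwise inequality of Morawetz type shows that they can do so only on a subspace of small dimension.

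The same argument describes the distribution of the eigenfunctions in space. Let $(\phi_j)$ be a real orthonormal basis of $L^2(\Omega)$ made of Dirichlet eigenfunctions, and put
\[
R_\lambda(\zeta):=\sum_{\lambda_j\ls\lambda}\int_\Omega\zeta\phi_j^2\du-\gamma_N\lambda^{N/2}\int_\Omega\zeta\du.
\]

\begin{prop}\label{prop1.4}
In the setting of Theorem \ref{thm1.1}, the right hand side of \eqref{e1.3} bounds $|R_\lambda(\zeta)|$ for every $1$-Lipschitz function $\zeta:X\to[-1,1]$.
\end{prop}

\begin{exam}
On the round sphere $\mathbb S^N$, the eigenvalue $k(k+N-1)$ has multiplicity comparable to $k^{N-1}$. So the counting function has jumps of order $\lambda^{(N-1)/2}$, and the order in \eqref{e1.4} cannot be improved.
\end{exam}

\begin{rem}
(1) For $X=\mathbb R^N$, Theorem \ref{thm1.2}(ii) gives the known bounds of Courant \cite{cou} and Lapidus \cite{lap}; see also Netrusov and Safarov \cite{ns}. For $\alpha<1$ the exponent is optimal already in $\mathbb R^N$ \cite{lap}. We do not know whether the logarithm is needed when $\alpha=1$. This case includes $\Omega=X$ for a compact space with boundary.

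(2) Several of our tools have a history. The sum rules in \S4.1 are localized forms of the Thomas--Reiche--Kuhn identities, which Harrell and Stubbe \cite{hs} used to prove universal eigenvalue inequalities. Commutator bounds like Proposition \ref{prop3.4} were proved for Schr\"odinger operators on $\mathbb R^N$ by Fournais and Mikkelsen \cite{fm} and by C\'ardenas and Lafleche \cite{cl}. The reduction of such bounds to spectral windows around the threshold comes from these works, and \cite{cl} also obtains quantitative local Weyl laws. The multiplier in \S3.2 is of the kind used for the Helmholtz equation by Perthame and Vega \cite{pv}. For Lipschitz metrics, the sharp sup-norm bound on spectral clusters is due to Smith \cite{smi}. Lemma \ref{lem3.1} is a variant of the weighted maximal function argument for splitting maps, as in \cite{bps}. Finally, we identify the constant $\gamma_N$ by means of \cite[Lemma 4.4]{zz}.
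\end{rem}

\subsubsection*{Organization of the paper}
Section 2 lists the facts about $RCD$ spaces that we use. Section 3 contains the pointwise inequality and the commutator estimate. In Section 4 we prove a local Weyl law and deduce the results stated above.

\section{Preliminaries}

From now on, $(X,d,\mu)$ is a non-collapsed $RCD(K,N)$ space with $K\ls0$ and $N\gs2$, and $\Omega\subset X$ is bounded and open. We put $\tau_j:=\sqrt{\lambda_j}$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $K$ and $N$, and integrals are taken with respect to $\mu$. For $B=B_r(x)$ we write $\frac12B:=B_{r/2}(x)$.

\subsection{Non-collapsed $RCD(K,N)$ spaces}

The space $X$ is proper and geodesic. By the Bishop--Gromov inequality, $\mu(B_r(x))/v_K(r)$ is non-increasing in $r$. The local Poincar\'e inequality holds, with the same ball on both sides \cite{raj,hk}. We use the following results of De Philippis and Gigli \cite{dg}.
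\begin{itemize}
\item One has $\mu(B_r(x))\ls v_K(r)$. The density $\vartheta(x):=\lim_{r\to0}\mu(B_r(x))/v_K(r)$ is lower semi-continuous, and it equals $1$ at regular points, hence almost everywhere. The tangent module has dimension $N$.
\item A sequence of pointed non-collapsed $RCD(K,N)$ spaces with $\mu(B_1(p_i))\gs v_0>0$ has a subsequence converging, in the pointed measured Gromov--Hausdorff sense, to a non-collapsed $RCD(K,N)$ space.
\item If $|K|r^2\ls\varepsilon$ and $\mu(B_r(x))\gs(1-\varepsilon)\omega_Nr^N$, then $B_{r/2}(x)$, rescaled by $r^{-1}$, is Gromov--Hausdorff close to a Euclidean ball, uniformly as $\varepsilon\to0$.
\item Let $\mathcal S^k$ be the set of points at which no tangent cone splits off $\mathbb R^{k+1}$. The singular set is $\mathcal S^{N-1}$, and $\dim_{\mathscr H}\mathcal S^k\ls k$.
\end{itemize}
The boundary $\partial X$ is the closure of $\mathcal S^{N-1}\backslash\mathcal S^{N-2}$. In \S4.3 we need two theorems of Bru\`e, Naber and Semola.

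\begin{thm}[{\cite[Theorems 1.4 and 1.6]{bns}}]\label{thm2.1}
{\rm (i)} If $\mu(B_1(p))\gs v_0>0$, then $\mu(\{x\in B_1(p):d(x,\partial X)<r\})\ls C_{K,N,v_0}\,r$ for all $r\in(0,1)$.

{\rm (ii)} If non-collapsed $RCD(K,N)$ spaces $(X_i,p_i)$ with $\partial X_i\cap B_2(p_i)=\varnothing$ converge to a non-collapsed space $(Y,p)$ of the same dimension, then $\partial Y\cap B_1(p)=\varnothing$.
\end{thm}

\subsection{Second order calculus}

If $r\ls1$, and $\psi$ and $\Delta\psi$ are bounded near $\overline{B_{8r}(x)}$, then $\psi$ is locally Lipschitz there, and by \cite[Theorem 3.1]{jia},
\begin{equation}\label{e2.1}
r\|\nabla\psi\|_{L^\infty(B_r(x))}\ls C\big(\|\psi\|_{L^\infty(B_{8r}(x))}+r^2\|\Delta\psi\|_{L^\infty(B_{8r}(x))}\big).
\end{equation}
Let $\mathcal D$ be the space of compactly supported Lipschitz functions in $D(\Delta)$ with bounded Laplacian. For $r\ls10$ there is a \emph{good cut-off function} $\eta\in\mathcal D$, supported in $B_{2r}(x)$ and equal to $1$ on $B_r(x)$, with $0\ls\eta\ls1$ and $r|\nabla\eta|+r^2|\Delta\eta|\ls C$ \cite[Lemma 3.1]{mn}. By \cite[\S3.3]{gig}, for $u,\psi\in\mathcal D$ we have $\ip{\nabla u}{\nabla\psi}\in H^1(X)$ and
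\begin{gather}
\nabla\ip{\nabla u}{\nabla\psi}=\Hess u(\nabla\psi,\cdot)+\Hess\psi(\nabla u,\cdot),\label{e2.2}\\
\int|\Hess u|^2\ls\int\big((\Delta u)^2-K|\nabla u|^2\big).\label{e2.3}
\end{gather}

All our vector fields are finite sums $V=\sum_bg_b\nabla u_b$ with $u_b\in\mathcal D$ and $g_b\in H^1_{\rm loc}\cap L^\infty$. The divergence and the symmetrized covariant derivative of such a field are
\[
\dv V=\sum_b\big(\ip{\nabla g_b}{\nabla u_b}+g_b\Delta u_b\big),\quad
S_V=\sum_b\big({\rm sym}(\nabla g_b\otimes\nabla u_b)+g_b\Hess u_b\big),
\]
and both are in $L^2$. For $\psi,\psi'\in\mathcal D$ we have the Rellich identity
\begin{equation}\label{e2.4}
-\int\big(\Delta\psi\ip V{\nabla\psi'}+\Delta\psi'\ip V{\nabla\psi}\big)=\int\big(2S_V(\nabla\psi,\nabla\psi')-\dv V\ip{\nabla\psi}{\nabla\psi'}\big).
\end{equation}
Indeed, integration by parts and \eqref{e2.2} turn the left hand side into the integral of $2S_V(\nabla\psi,\nabla\psi')+\ip V{\nabla\ip{\nabla\psi}{\nabla\psi'}}$. A second integration by parts gives \eqref{e2.4}.

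\subsection{Regular balls}

For a parameter $\varepsilon\in(0,1/2]$, let $\sigma(x)$ be the supremum of all $r\in(0,\varepsilon]$ such that $B_r(x)\subset\Omega$ and
\[
\mu(B_s(y))\gs(1-\varepsilon)\omega_Ns^N\quad\text{whenever } s>0 \text{ and } d(x,y)+s\ls r.
\]
We put $\sigma(x)=0$ if there is no such $r$. The function $\sigma$ is $1$-Lipschitz.

We take $\varepsilon_0:=\varepsilon/2$ in the definition of $\rho$. Then
\begin{equation}\label{e2.5}
\sigma\gs c_\varepsilon\,\rho\quad{\rm on}\ \Omega,
\end{equation}
where $c_\varepsilon\in(0,\varepsilon]$ is so small that $(1-\varepsilon_0)v_K(r)\gs(1-\varepsilon)v_K((1+c_\varepsilon)r)$ for all $r\ls1$. Indeed, if $r<\rho(x)$ and $d(x,y)\ls c_\varepsilon r$, then $B_{(1+c_\varepsilon)r}(y)\supset B_r(x)$, and we can apply the Bishop--Gromov inequality at $y$.

\begin{defn}
A ball $B_r(x)$ is called \emph{regular} if $\sigma(x)\gs100r$.
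\end{defn}

We often rescale a regular ball to radius $1$, replacing $(d,\mu,\sigma,\tau_j)$ by $(d/r,\mu/r^N,\sigma/r,r\tau_j)$. Since $r\ls1$ and $K\ls0$, the new space is still a non-collapsed $RCD(K,N)$ space. We then speak of a \emph{regular unit ball}.

For a map $u=(u_1,\dots,u_N)$, let $G=(\ip{\nabla u_a}{\nabla u_b})_{a,b}$ be its Gram matrix. Matrices carry the Euclidean norm.

\begin{lem}\label{lem2.3}
There are $C_0,\delta_0>0$, depending only on $K$ and $N$, such that the following holds for every $\delta>0$, if $\varepsilon\ls\varepsilon(K,N,\delta)$.
\begin{itemize}
\item[(a)] If $B_r(x)$ is regular, there is a harmonic map $u:B_{10r}(x)\to\mathbb R^N$ with $u(x)=0$, $|\nabla u_a|\ls C_0$ and $\fint_{B_{10r}(x)}(|G-I|+r^2|\Hess u|^2)\ls\delta$.
\item[(b)] Let $\sigma(y)\gs10t$, and let $u:B_{2t}(y)\to\mathbb R^N$ be harmonic with $|\nabla u_a|\ls C_0$ and $\fint_{B_{2t}(y)}|G-I|\ls\delta_0$. Then $|u(z)-u(y)|\gs t/2$ whenever $d(y,z)=t$.
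\end{itemize}
\end{lem}

\begin{proof}
By \S2.1, the rescaled ball $B_{40r}(x)$ is close to a Euclidean ball in the measured Gromov--Hausdorff sense. So (a) is the existence theorem for $\delta$-splitting maps; see \cite[\S3]{bns} and \cite{bps}.

If (b) failed, we would have counterexamples with $\varepsilon,\delta_0\to0$, rescaled so that $t=1$. The balls $B_4(y)$ converge to a Euclidean ball. By the stability of harmonic functions \cite{ah}, a subsequence of the maps converges, locally uniformly and strongly in $H^1$ on smaller balls, to a harmonic map on $B_2(0)\subset\mathbb R^N$ with $G=I$. Such a map is a rigid motion, which is a contradiction.
\end{proof}

\subsection{Dirichlet eigenfunctions}

The Dirichlet heat kernel $H^\Omega$ is bounded by the heat kernel of $X$. So the Gaussian upper bound \cite{jlz} gives
\begin{equation}\label{e2.6}
\sum_{\tau_j\ls\tau}\phi_j(x)^2\ls eH^\Omega(x,x,\tau^{-2})\ls\frac{C}{\mu(B_{1/\tau}(x))},\qquad x\in\Omega,\ \tau\gs1.
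\end{equation}
Since $\mu(B_{1/\tau}(x))\ls C\tau^{-N}$, it follows that
\begin{equation}\label{e2.7}
|R_\lambda(\zeta)|\ls C\int_\Omega\frac{|\zeta(x)|}{\mu(B_{1/\sqrt\lambda}(x))}\du(x),\qquad\lambda\gs1.
\end{equation}
By \cite[Lemma 4.4]{zz} (see also \cite{aht}), $t^{N/2}H^\Omega(x,x,t)\to(4\pi)^{-N/2}$ as $t\to0$, for almost every $x\in\Omega$. Dominated convergence and Karamata's theorem, applied to $\zeta^+$ and $\zeta^-$, give
\begin{equation}\label{e2.8}
\lim_{\lambda\to\infty}\lambda^{-N/2}R_\lambda(\zeta)=0,\qquad\forall\ \zeta\in L^\infty(\Omega).
\end{equation}

We shall use the following observation twice. Let $E$ be a finite dimensional Hilbert space with an orthonormal basis $(\psi_i)$, and let $J:E\to L^\infty(B;\mathbb C^m)$ be linear. Then
\begin{equation}\label{e2.9}
\|J\psi\|_\infty^2\ls M\|\psi\|_E^2\ \ \forall\,\psi\in E\quad\Longrightarrow\quad\sum_i|J\psi_i|^2\ls mM\ \ \text{a.e.}
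\end{equation}
Indeed, for almost every $x$ the map $\psi\mapsto J\psi(x)$ has norm at most $M^{1/2}$ and rank at most $m$. We fix a measurable orthonormal frame, so that gradients take values in $\mathbb R^N$.

Let $B=B_1(x_0)$ be a regular unit ball, let $\tau\gs1$, and let $\psi\in{\rm span}\{\phi_j:\tau_j\ls2\tau\}$. By \eqref{e2.6}, $|\psi|+\tau^{-2}|\Delta\psi|\ls C\tau^{N/2}\|\psi\|_2$ on $B_{10}(x_0)$. Using \eqref{e2.1} with $r=1/\tau$, and then \eqref{e2.9}, we obtain
\begin{equation}\label{e2.10}
\sum_{\tau_j\ls2\tau}\big(\phi_j^2+\tau^{-2}|\nabla\phi_j|^2\big)\ls C\tau^N\quad\text{a.e. in }B.
\end{equation}

\section{Estimates for spectral clusters}

Let $\kappa\in(0,1/2]$ be a number depending only on $K$ and $N$, which will be chosen in the proof of Theorem \ref{thm4.2}. It determines $\varepsilon$ through Lemma \ref{lem3.1}. No constant $C$ in this section or in \S\S4.1--4.2 depends on $\kappa$ or $\varepsilon$.

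\subsection{Harmonic charts and their exceptional balls}

\begin{lem}\label{lem3.1}
If $\varepsilon=\varepsilon(K,N,\kappa)$ is small enough, then to each regular ball $B=B_r(x)$ one can assign a map $u\in\mathcal D^N$ and an at most countable family of balls $B_i=B_{r_i}(x_i)$ with the following properties.
\begin{itemize}
\item[(i)] The map $u$ is supported in $B_{8r}(x)$ and harmonic on $B_{4r}(x)$. Moreover, $|\nabla u|+r|\Delta u|\ls C$ and $\int|\Hess u|^2\ls Cr^{N-2}$.
\item[(ii)] $x_i\in B_{2r}(x)$, $r_i\ls r/2$, and $\sum_i(r_i/r)^{N-3/2}\ls\kappa$.
\item[(iii)] $|G-I|\ls1/4$ almost everywhere on $B_{2r}(x)\backslash\bigcup_i\frac12B_i$.
\item[(iv)] If $0<s\ls r$, and $y\in B$ lies in no $B_i$ with $r_i\gs s$, then $|u(z)-u(y)|\gs d(y,z)/2$ whenever $s\ls d(y,z)\ls r$.
\end{itemize}
\end{lem}

\begin{proof}
Rescale so that $r=1$. Let $u$ be the map of Lemma \ref{lem2.3}(a), multiplied by a good cut-off function equal to $1$ on $B_4(x)$. Then (i) follows from \eqref{e2.3}.

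Let $\mathcal F$ be the family of all balls $B_t(y)$, with $y\in B_2(x)$ and $t\ls2$, such that
\[
\int_{B_t(y)}|\Hess u|^2>\delta^{1/2}t^{N-3/2}.
\]
By Vitali's lemma there are disjoint balls $B_{t_i}(x_i)\in\mathcal F$ such that each $B_t(y)\in\mathcal F$ meets one of them with $t_i\gs t/2$. Put $r_i:=6t_i$. For this index $i$ we have $y\in\frac12B_i$ and $r_i\gs t$. Moreover,
\[
\sum_ir_i^{N-3/2}\ls C\delta^{-1/2}\int_{B_4(x)}|\Hess u|^2\ls C\delta^{1/2},
\]
which gives (ii) if $\delta$ is small.

Suppose now that $y\in B_2(x)$ and that $B_t(y)\notin\mathcal F$ for all $t\in[s,2]$. Since $|\nabla G|\ls C|\Hess u|$, the Poincar\'e inequality shows that the mean oscillation of $G$ on each of these balls is at most $C\delta^{1/4}t^{1/4}$. We also have $\fint_{B_2(y)}|G-I|\ls C\delta$. Summing over dyadic scales, we get
\[
\fint_{B_t(y)}|G-I|\ls C\delta^{1/4}\ls\min\{\delta_0,1/4\},\qquad\forall\ t\in[s,2],
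\]
if $\delta$ is small. Letting $s\to0$ at Lebesgue points of $G$ gives (iii). Lemma \ref{lem2.3}(b) gives (iv).
\end{proof}

We call $u$ the \emph{chart} of $B$, and the balls $B_i$ its \emph{children}. Since $\sigma(x_i)\gs\sigma(x)-2r$ and $r_i\ls r/2$, the children are again regular.

\subsection{A pointwise inequality}

The important feature of the next estimate is that one weight $W$ serves for all points and all functions.

\begin{prop}\label{prop3.2}
Let $B$ be a regular unit ball. There is a function $W\gs0$ with $\int W^{3/2}\ls C$ such that the following holds. Let $\tau\gs1$, let $\psi\in\mathcal D$ be supported in $B$, and put $f:=\Delta\psi+\tau^2\psi$ and $e(\psi):=\psi^2+\tau^{-2}|\nabla\psi|^2$. Then
\begin{equation}\label{e3.1}
\|e(\psi)\|_\infty\ls C\tau^{N-1}\Big(\int We(\psi)+\frac1\tau\int|f|\,e(\psi)^{1/2}\Big)+C\tau^{-4}\|f\|_\infty^2.
\end{equation}
\end{prop}

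\begin{proof}
Let $\mathcal T$ consist of $B$, its children, their children, and so on. For $B'=B_r(x)\in\mathcal T$ with chart $u$, put $W_{B'}:=(r^{-1}+|\Hess u|)\mathbf 1_{B_{2r}(x)}$. Then $\int W_{B'}^{3/2}\ls Cr^{N-3/2}$. By Lemma \ref{lem3.1}(ii), the function $W:=\sup_{B'\in\mathcal T}W_{B'}$ satisfies $\int W^{3/2}\ls C\sum_{k\gs0}\kappa^k\ls C$.

\emph{Step 1. Choice of a point and a chart.} Put $h:=1/\tau$, $M:=\|e(\psi)\|_\infty^{1/2}$ and $m:=\max|\psi|$. By \eqref{e2.1} at scale $h$, we have $M\ls C(m+h^2\|f\|_\infty)$. If $m\ls h^2\|f\|_\infty$, then \eqref{e3.1} holds. So we assume that $0<M\ls Cm$. Choose $y\in B$ with $|\psi(y)|=m$. As $\psi$ is $\tau M$-Lipschitz, there is $c\in(0,1/2)$ such that
\begin{equation}\label{e3.2}
|\psi|\gs cM\quad{\rm on}\ B_{ch}(y).
\end{equation}
Starting from $B$, pass to a child that contains $y$ and has radius at least $h$, for as long as this is possible. The radius is at least halved at each step. So we stop at a ball $B'=B_r(x)\in\mathcal T$ with $y\in B'$ and $r\gs h$, such that $y$ lies in no child of $B'$ of radius at least $h$. Let $u$ be the chart of $B'$.

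\emph{Step 2. The multiplier.} Let $\ell:=\Lambda h$, where $\Lambda\gs1$ will be chosen later. Until then, the constants do not depend on $\Lambda$. On $\mathbb R^N$ define
\[
q(\xi):=(\ell^2+|\xi|^2)^{1/2},\qquad\Phi:=q-\tfrac\ell2\log q.
\]
The derivatives of $\Phi$ of order $k=1,2,3$ are bounded by $Cq^{1-k}$, and
\begin{equation}\label{e3.3}
(\Phi_{ab})=\frac{\ell}{2q^2}\,\frac{\xi\otimes\xi}{q^2}+\frac1q\Big(1-\frac\ell{2q}\Big)\Big(I-\frac{\xi\otimes\xi}{q^2}\Big)\gs\frac{\ell}{2q^2}\,I.
\end{equation}
From now on, $q$ and the derivatives of $\Phi$ are evaluated at $\xi=u-u(y)$. Let $\chi:X\to[0,1]$ be $(2/r)$-Lipschitz, equal to $1$ on $B_{r/2}(y)$ and to $0$ outside $B_r(y)$. Put
\[
V:=\chi\sum_a\Phi_a\nabla u_a,\qquad\Theta:=\chi\sum_{a,b}\Phi_{ab}G_{ab},\qquad w:=\frac{\chi\ell}{q^2}.
\]
On $B_r(y)\subset B_{2r}(x)$ the map $u$ is harmonic, and $|\nabla\chi|+|\Hess u|\ls2W$. Using also \eqref{e3.3} and $q\gs\ell\gs h$, we find
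\begin{gather}
|\dv V-\Theta|\ls CW,\qquad 2S_V(\nabla\psi,\nabla\psi)\gs w\sum_a\ip{\nabla u_a}{\nabla\psi}^2-CW|\nabla\psi|^2,\label{e3.4}\\
|V|\ls C,\qquad|\Theta|+w\ls C\tau,\qquad|\nabla\Theta|+|\nabla w|\ls C(w/\ell+\tau W).\label{e3.5}
\end{gather}

We claim that
\begin{equation}\label{e3.6}
w|\nabla\psi|^2\ls2w\sum_a\ip{\nabla u_a}{\nabla\psi}^2+4W|\nabla\psi|^2\quad\text{a.e.}
\end{equation}
Where $|G-I|\ls1/4$, this holds because the tangent module has dimension $N$. Almost every other point $z\in B_r(y)$ lies in $\frac12B_i$ for some child $B_i$ of $B'$, so that $W(z)\gs1/r_i$. If $r_i<2h$, then $q(z)\gs r_i/2$. If $r_i\gs2h$, then $y\notin B_i$. Hence $d(y,z)\gs r_i/2\gs h$, and Lemma \ref{lem3.1}(iv) gives $q(z)\gs r_i/4$. In both cases $w(z)\ls1/q(z)\ls4W(z)$. This proves \eqref{e3.6}.

\emph{Step 3. Integration.} Put
\[
\mathcal I:=\tau^2\int w\,e(\psi),\qquad\mathcal E:=\tau^2\int We(\psi)+\tau\int|f|\,e(\psi)^{1/2}.
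\]
For $g=\Theta$ and for $g=w$, we test the equation $\Delta\psi+\tau^2\psi=f$ with $g\psi$. By \eqref{e3.5},
\begin{equation}\label{e3.7}
\Big|\int g\big(|\nabla\psi|^2-\tau^2\psi^2\big)\Big|=\Big|\int\big(gf\psi+\psi\ip{\nabla g}{\nabla\psi}\big)\Big|\ls C\Big(\mathcal E+\frac{\mathcal I}\Lambda\Big).
\end{equation}
The identity \eqref{e2.4} with $\psi'=\psi$ reads
\[
2\int S_V(\nabla\psi,\nabla\psi)=\int\dv V\big(|\nabla\psi|^2-\tau^2\psi^2\big)-2\int f\ip V{\nabla\psi}.
\]
Combining it with \eqref{e3.4}, \eqref{e3.6}, and \eqref{e3.7} for $g=\Theta$, we get $\int w|\nabla\psi|^2\ls C(\mathcal E+\mathcal I/\Lambda)$. Then \eqref{e3.7} for $g=w$ gives $\mathcal I\ls C(\mathcal E+\mathcal I/\Lambda)$. We fix $\Lambda=\Lambda(K,N)$ so large that $\mathcal I\ls C\mathcal E$.

On $B_{ch}(y)$ we now have $\chi=1$ and $q\ls Ch$, so $w\gs\tau/C$. This ball has measure at least $h^N/C$. Hence \eqref{e3.2} gives $\tau^{3-N}M^2\ls C\mathcal I\ls C\mathcal E$, and \eqref{e3.1} follows.
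\end{proof}

\subsection{Hermitian forms on a spectral cluster}

Let $B$ be a regular unit ball, and let $\eta$ be a good cut-off function supported in $B$ and equal to $1$ on $\frac12B$. For $1\ls L\ls\tau$ put
\[
E_L:={\rm span}_{\mathbb C}\{\phi_j:|\tau_j-\tau|\ls L\},\qquad J\psi:=\big(\eta\psi,\tau^{-1}\nabla(\eta\psi)\big).
\]
We give $E_L$ the $L^2$ norm. The map $J:E_L\to L^2(B;\mathbb C^{N+1})$ has norm at most $C$. We write $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm.

\begin{lem}\label{lem3.3}
Let $U\gs0$ with $\int_BU^{3/2}\ls1$. If $T$ is a Hermitian form on $E_L$ such that
\[
|T(\psi,\psi)|\ls\min\Big\{\|\psi\|_2^2,\ \frac1L\int_BU|J\psi|^2\Big\},\qquad\forall\ \psi\in E_L,
\]
then $\|T\|_\HS^2\ls C\tau^{N-1}L^{-1/2}$.
\end{lem}

\begin{proof}
For $\psi\in E_L$, the function $(\Delta+\tau^2)\psi$ lies in $E_L$ and has norm at most $3L\tau\|\psi\|_2$. Therefore
\[
f:=(\Delta+\tau^2)(\eta\psi)=\eta(\Delta+\tau^2)\psi+2\ip{\nabla\eta}{\nabla\psi}+\psi\Delta\eta
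\]
satisfies $\|f\|_2\ls CL\tau\|\psi\|_2$. By \eqref{e2.10}, it also satisfies $\|f\|_\infty\ls CL\tau^{1+N/2}\|\psi\|_2$. We apply Proposition \ref{prop3.2} to the real and imaginary parts of $\eta\psi$. Since $L\ls\tau$, we get
\begin{equation}\label{e3.8}
\|J\psi\|_\infty^2\ls C\tau^{N-1}\Big(L\|\psi\|_2^2+\int_BW|J\psi|^2\Big).
\end{equation}

Write $U+W=U_1+U_2$, where $U_1$ is the part of $U+W$ on the set $\{U+W\ls L\}$. Then
\begin{equation}\label{e3.9}
\frac1L\int_BU_1^2+\int_BU_2\ls L^{-1/2}\int_B(U+W)^{3/2}\ls CL^{-1/2}.
\end{equation}
Define non-negative forms on $E_L$ by $Q_k(\psi,\psi):=L^{-1}\int_BU_k|J\psi|^2$ for $k=1,2$. Let $(\psi_i)$ be an orthonormal basis of $E_L$ that diagonalizes $Q_2$, with eigenvalues $a_i\gs0$. Since $W\ls L+U_2$, the right hand side of \eqref{e3.8} is at most $CL\tau^{N-1}(\|\psi\|_2^2+Q_2(\psi,\psi))$. We apply \eqref{e2.9} with the Hilbert norm $(\|\psi\|_2^2+Q_2(\psi,\psi))^{1/2}$ and obtain
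\begin{equation}\label{e3.10}
\sum_i\frac{|J\psi_i|^2}{1+a_i}\ls CL\tau^{N-1}\quad\text{a.e. in }B.
\end{equation}
Multiplying by $U_2/L$ and integrating, we find
\begin{equation}\label{e3.11}
\sum_i\frac{a_i}{1+a_i}\ls C\tau^{N-1}\int_BU_2\ls C\tau^{N-1}L^{-1/2}.
\end{equation}

Let $E':={\rm span}\{\psi_i:a_i\ls1\}$. By \eqref{e3.11}, both ${\rm codim}\,E'$ and $\|Q_2|_{E'}\|_\HS^2=\sum_{a_i\ls1}a_i^2$ are at most $C\tau^{N-1}L^{-1/2}$. The operator associated with $Q_1$ is $L^{-1}J^*U_1J$. So \eqref{e3.10} and \eqref{e3.9} give
\[
\|Q_1|_{E'}\|_\HS^2\ls\frac C{L^2}\sum_{a_i\ls1}\int_BU_1^2|J\psi_i|^2\ls\frac{C\tau^{N-1}}L\int_BU_1^2\ls C\tau^{N-1}L^{-1/2}.
\]
We have $\pm T\ls Q_1+Q_2$. Evaluating this on an orthonormal eigenbasis of $T|_{E'}$ shows that $\|T|_{E'}\|_\HS\ls\|(Q_1+Q_2)|_{E'}\|_\HS$. Finally, $T$ has operator norm at most $1$, so each row and each column of its matrix in the basis $(\psi_i)$ has length at most $1$. Hence $\|T\|_\HS^2\ls\|T|_{E'}\|_\HS^2+2\,{\rm codim}\,E'$, and the lemma follows.
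\end{proof}

\subsection{Commutators with a spectral projection}

For a vector field $V$ as in \S2.2 with compact support in $\Omega$, define the antisymmetric matrix
\begin{equation}\label{e3.12}
A^V_{jk}:=\int\ip V{\phi_k\nabla\phi_j-\phi_j\nabla\phi_k}=\int\phi_k\big(2\ip V{\nabla\phi_j}+\phi_j\dv V\big).
\end{equation}

\begin{prop}\label{prop3.4}
Let $B$ be a regular unit ball. Suppose that $V$, $S_V$ and $\dv V$ vanish almost everywhere outside $\frac12B$, and that $\|V\|_\infty+\|S_V\|_2+\|\dv V\|_2\ls1$. Then
\[
\sum_{\tau_j\ls\tau<\tau_k}|A^V_{jk}|^2\ls C\tau^{N+1},\qquad\forall\ \tau\gs1.
\]
\end{prop}

\begin{proof}
Put $U:=|V|+|S_V|+|\dv V|$, so that $\|U\|_{3/2}+\|U\|_2\ls C$. Define
\begin{gather*}
P_{jk}:=\int\phi_k\ip V{\nabla\phi_j},\qquad D_{jk}:=\int\phi_j\phi_k\dv V,\\
T_{jk}:=\int\big(2S_V(\nabla\phi_j,\nabla\phi_k)-\dv V\ip{\nabla\phi_j}{\nabla\phi_k}\big)+\tau^2D_{jk}.
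\end{gather*}
Then $P_{jk}-P_{kj}=A^V_{jk}$ and $P_{jk}+P_{kj}=-D_{jk}$. The identity \eqref{e2.4}, applied to $\eta\phi_j$ and $\eta\phi_k$, gives
\begin{equation}\label{e3.13}
\begin{split}
T_{jk}&=(\lambda_j-\tau^2)P_{kj}+(\lambda_k-\tau^2)P_{jk}\\
&=\tfrac12(\lambda_k-\lambda_j)A^V_{jk}-\tfrac12(\lambda_j+\lambda_k-2\tau^2)D_{jk}.
\end{split}
\end{equation}
Consequently,
\begin{equation}\label{e3.14}
|A^V_{jk}|\ls\frac{2|T_{jk}|}{\lambda_k-\lambda_j}+|D_{jk}|\qquad{\rm if}\ \tau_j\ls\tau<\tau_k.
\end{equation}
The last term is harmless, because Parseval's identity and \eqref{e2.10} give
\begin{equation}\label{e3.15}
\sum_{\tau_j\ls\tau}\sum_kD_{jk}^2\ls\int U^2\sum_{\tau_j\ls\tau}\phi_j^2\ls C\tau^N.
\end{equation}
Every pair $(j,k)$ with $\tau_j\ls\tau<\tau_k$ falls under one of the following three cases.

\emph{Case 1: $\tau_k-\tau_j\ls1$.} Then $\phi_j,\phi_k\in E_1$. By the first expression in \eqref{e3.12}, the Hermitian form on $E_1$ with matrix $\sqrt{-1}\,A^V$ is bounded in absolute value by $C\tau\int|V||J\psi|^2$, and hence also by $C\tau\|\psi\|_2^2$. We divide it by $C\tau$ and apply Lemma \ref{lem3.3} with $L=1$. These pairs contribute at most $C\tau^{N+1}$.

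\emph{Case 2: $L/2<\tau_k-\tau_j\ls L$, where $L\in\{2,4,8,\dots\}$ and $L\ls\tau$.} Then $\phi_j,\phi_k\in E_L$ and $\lambda_k-\lambda_j\gs L\tau/2$. On $E_L$ the matrix $P$ has operator norm at most $2\tau$. By the first line of \eqref{e3.13}, $T$ has operator norm at most $12L\tau^2$ there. By the definition of $T$, we also have $|T(\psi,\psi)|\ls C\tau^2\int U|J\psi|^2$. So Lemma \ref{lem3.3} applies to $T/(CL\tau^2)$. For the pairs in question it gives
\[
\sum\frac{T_{jk}^2}{(\lambda_k-\lambda_j)^2}\ls C\,\frac{(L\tau^2)^2}{(L\tau)^2}\,\tau^{N-1}L^{-1/2}=C\tau^{N+1}L^{-1/2}.
\]
The sum over dyadic $L$ is at most $C\tau^{N+1}$.

\emph{Case 3: $\tau_k-\tau_j>\tau/2$.} Then $\lambda_k-\lambda_j\gs\tau\tau_k/2\gs\tau^2/2$. We can write $T_{jk}=\int\ip{Y_j}{\nabla\phi_k}+\tau^2D_{jk}$ with $|Y_j|\ls CU|\nabla\phi_j|$. The fields $\nabla\phi_k/\tau_k$ are orthonormal. By Bessel's inequality, \eqref{e2.10} and \eqref{e3.15},
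\[
\sum\frac{T_{jk}^2}{(\lambda_k-\lambda_j)^2}\ls\frac C{\tau^2}\int U^2\sum_{\tau_j\ls\tau}|\nabla\phi_j|^2+C\tau^N\ls C\tau^N.
\]

Together with \eqref{e3.14} and \eqref{e3.15}, the three cases prove the proposition.
\end{proof}

\section{Weyl's law with a remainder}

For a ball $B=B_r(x)$, let $\mathcal A(B)$ be the space of functions in $H^1(X)\cap L^\infty(X)$ that vanish almost everywhere outside $B$. We give it the norm
\[
\|\zeta\|_B:=r^{N-1}\|\zeta\|_\infty+r^{N/2}\|\nabla\zeta\|_2.
\]
Both $R_\lambda(\zeta)$ and $\lambda^{(N-1)/2}\|\zeta\|_B$ are invariant under rescaling.

\subsection{Sum rules in one chart}

\begin{lem}\label{lem4.1}
Let $B=B_r(x)$ with $\sigma(x)\gs10^4r$, and let $G$ be the Gram matrix of its chart $u$. If $\zeta\in\mathcal A(B)$ vanishes almost everywhere on $\{|G-I|>1/2\}$, then
\[
|R_\lambda(\zeta)|\ls C\lambda^{(N-1)/2}\|\zeta\|_B,\qquad\forall\ \lambda\gs r^{-2}.
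\]
\end{lem}

\begin{proof}
We may assume that $r=1$ and $\|\zeta\|_B=1$. Fix a smooth, compactly supported, matrix-valued function $\Gamma$ with $\Gamma(G)=G^{-1}$ for $|G-I|\ls1/2$. Put $V_a:=\zeta\sum_b\Gamma_{ab}(G)\nabla u_b$. Since the tangent module has dimension $N$,
\begin{equation}\label{e4.1}
\sum_aV_a\otimes\nabla u_a=\zeta\cdot{\rm Id}.
\end{equation}
Define
\[
m_j:=\int\zeta\phi_j^2,\qquad u^a_{jk}:=\int u_a\phi_j\phi_k,\qquad\nu_{jk}:=\sum_aA^{V_a}_{jk}A^{\nabla u_a}_{jk}.
\]
From $2\ip{\nabla u_a}{\nabla\phi_j}+\phi_j\Delta u_a=(\Delta+\lambda_j)(u_a\phi_j)$ we get
\begin{equation}\label{e4.2}
A^{\nabla u_a}_{jk}=(\lambda_j-\lambda_k)u^a_{jk}.
\end{equation}
So $\nu$ is symmetric, and $\nu_{jk}=0$ when $\lambda_j=\lambda_k$.

The ball $B_{16}(x)$ is regular. By Lemma \ref{lem3.1}(i), the fields $V_a$ and $\nabla u_a$ satisfy the assumptions of Proposition \ref{prop3.4} on this ball, after rescaling and division by a constant $C$. By the Cauchy--Schwarz inequality,
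\begin{equation}\label{e4.3}
\sum_{\lambda_j\ls t<\lambda_k}|\nu_{jk}|\ls Ct^{(N+1)/2},\qquad\forall\ t\gs1.
\end{equation}

Parseval's identity, \eqref{e3.12} and \eqref{e4.1} give two sum rules. The first is
\begin{equation}\label{e4.4}
\sum_{a,k}A^{V_a}_{jk}u^a_{jk}=\sum_a\int u_a\dv(\phi_j^2V_a)=-Nm_j.
\end{equation}
The second is
\begin{equation}\label{e4.5}
\begin{split}
\sum_k\nu_{jk}&=\sum_a\int\big(2\ip{V_a}{\nabla\phi_j}+\phi_j\dv V_a\big)\big(2\ip{\nabla u_a}{\nabla\phi_j}+\phi_j\Delta u_a\big)\\
&=:4\lambda_jm_j+e_j.
\end{split}
\end{equation}
Here the leading part is $4\int\zeta|\nabla\phi_j|^2=4\lambda_jm_j-4\int\phi_j\ip{\nabla\zeta}{\nabla\phi_j}$. Hence
\[
|e_j|\ls C\int_B\Big(1+|\nabla\zeta|+\sum_a|\dv V_a|\Big)\big(\phi_j^2+|\phi_j||\nabla\phi_j|\big),
\]
and \eqref{e2.10} gives
\begin{equation}\label{e4.6}
\sum_{\lambda_j\ls4\lambda}|e_j|\ls C\lambda^{(N+1)/2},\qquad\forall\ \lambda\gs1.
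\end{equation}

Fix $\lambda\gs1$, and consider the function
\[
F(t):=\max\{t,\lambda\}^{-N/2}-\max\{t,4\lambda\}^{-N/2},\qquad t\gs0.
\]
Its left derivative is $g(t):=-\frac N2t^{-N/2-1}\mathbf 1_{(\lambda,4\lambda]}(t)$, and
\begin{equation}\label{e4.7}
4tg(t)+2NF(t)=2N\big(\lambda^{-N/2}\mathbf 1_{[0,\lambda]}(t)-(4\lambda)^{-N/2}\mathbf 1_{[0,4\lambda]}(t)\big).
\end{equation}
We multiply \eqref{e4.4} by $F(\lambda_j)$ and \eqref{e4.5} by $g(\lambda_j)$, and sum over $j$. Only finitely many $j$ contribute, and the rows of all the matrices are in $\ell^2$. So the double sums converge absolutely. Symmetrizing in $j,k$ and using \eqref{e4.2}, we get
\begin{align*}
-N\sum_jF(\lambda_j)m_j&=\sum_{\lambda_j<\lambda_k}\frac{F(\lambda_k)-F(\lambda_j)}{\lambda_k-\lambda_j}\,\nu_{jk},\\
\sum_jg(\lambda_j)(4\lambda_jm_j+e_j)&=\sum_{\lambda_j<\lambda_k}\big(g(\lambda_j)+g(\lambda_k)\big)\nu_{jk}.
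\end{align*}
Subtract twice the first identity from the second. By \eqref{e4.7},
\begin{equation}\label{e4.8}
2N\Big(\frac{R_\lambda(\zeta)}{\lambda^{N/2}}-\frac{R_{4\lambda}(\zeta)}{(4\lambda)^{N/2}}\Big)=\sum_{\lambda_j<\lambda_k}Z(\lambda_j,\lambda_k)\,\nu_{jk}-\sum_jg(\lambda_j)e_j,
\end{equation}
where
\[
Z(s,s'):=g(s)+g(s')-\frac2{s'-s}\int_s^{s'}g(t)\,{\rm d}t.
\]

The function $g$ is left continuous and of bounded variation. Therefore $|Z(s,s')|\ls|{\rm d}g|([s,s'))$. The measure $|{\rm d}g|$ is supported in $[\lambda,4\lambda]$ and has total mass $N\lambda^{-N/2-1}$. By \eqref{e4.3},
\[
\sum_{\lambda_j<\lambda_k}|Z(\lambda_j,\lambda_k)\,\nu_{jk}|\ls\int\sum_{\lambda_j\ls t<\lambda_k}|\nu_{jk}|\ |{\rm d}g|(t)\ls C\lambda^{-1/2}.
\]
By \eqref{e4.6}, the last sum in \eqref{e4.8} is also bounded by $C\lambda^{-1/2}$. We now add up \eqref{e4.8} for $\lambda,4\lambda,4^2\lambda,\dots$ and use \eqref{e2.8}. This gives $\lambda^{-N/2}|R_\lambda(\zeta)|\ls C\lambda^{-1/2}$, as required.
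\end{proof}

\subsection{The local Weyl law}

We next remove the restriction on the support of $\zeta$.

\begin{thm}\label{thm4.2}
Let $\lambda\gs1$, and let $B=B_r(x)$ satisfy $\sigma(x)\gs10^4r+2\lambda^{-1/2}$. Then
\[
|R_\lambda(\zeta)|\ls C\lambda^{(N-1)/2}\|\zeta\|_B,\qquad\forall\ \zeta\in\mathcal A(B).
\]
\end{thm}

\begin{proof}
Fix $\lambda=\tau^2$, and let $\mathcal B$ be the family of all balls that satisfy the assumption. By Lemma \ref{lem3.1}(ii), the children of a ball in $\mathcal B$ are in $\mathcal B$. Let $M$ be the supremum of $\tau^{1-N}|R_\lambda(\zeta)|$ over all $B\in\mathcal B$ and all $\zeta\in\mathcal A(B)$ with $\|\zeta\|_B\ls1$.

Take such $B=B_r(x)$ and $\zeta$. For $y\in B$ we have $\mu(B_{1/\tau}(y))\gs c\tau^{-N}$. So \eqref{e2.7} gives
\begin{equation}\label{e4.9}
\tau^{1-N}|R_\lambda(\zeta)|\ls C\tau r.
\end{equation}
In particular $M<\infty$.

Suppose that $\tau r\gs1$. Let $G$ be the Gram matrix of the chart of $B$, and order the children $B_i$ so that $r_1\gs r_2\gs\cdots$. Let $\chi_i:X\to[0,1]$ be $(2/r_i)$-Lipschitz, equal to $1$ on $\frac12B_i$ and to $0$ outside $B_i$. Put $\chi_0:=0$ and
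\begin{equation}\label{e4.10}
\theta_i:=\max_{0\ls k\ls i}\chi_k-\max_{0\ls k<i}\chi_k.
\end{equation}
Then $\theta_i\gs0$ vanishes outside $B_i$ and is $(4/r_i)$-Lipschitz. Moreover, $\sum_i\theta_i\ls1$, with equality on $\bigcup_i\frac12B_i$.

Fix a smooth function $\beta$ of a matrix variable, equal to $1$ for $|G-I|\ls1/4$ and to $0$ for $|G-I|\gs1/2$. Put $\zeta':=\beta(G)\zeta$ and $\zeta'':=\zeta-\zeta'$. By Lemma \ref{lem3.1}(i), $\|\zeta'\|_B+\|\zeta''\|_B\ls C$. By Lemma \ref{lem3.1}(iii),
\[
\zeta=\zeta'+\sum_i\theta_i\zeta''\quad{\rm in}\ L^1.
\]
Using the Cauchy--Schwarz inequality, $\sum_i\theta_i^2\ls1$ and Lemma \ref{lem3.1}(ii), we find
\[
\sum_i\|\theta_i\zeta''\|_{B_i}\ls C\|\zeta''\|_\infty\sum_ir_i^{N-1}+\Big(\sum_ir_i^N\Big)^{1/2}\|\nabla\zeta''\|_2\ls C_1\kappa^{1/2},
\]
where $C_1$ depends only on $K$ and $N$. We now fix $\kappa\in(0,1/2]$ so that $C_1\kappa^{1/2}\ls1/2$. This also fixes $\varepsilon$ and $\varepsilon_0$.

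The functional $R_\lambda$ is continuous on $L^1(\Omega)$ by \eqref{e2.7}. We apply Lemma \ref{lem4.1} to $\zeta'$, and the definition of $M$ to each $\theta_i\zeta''$. This gives $\tau^{1-N}|R_\lambda(\zeta)|\ls C+M/2$. By \eqref{e4.9}, the same bound holds when $\tau r<1$. Hence $M\ls C+M/2$, and so $M\ls2C$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm1.1} and Proposition \ref{prop1.4}]
Let $\zeta:X\to[-1,1]$ be $1$-Lipschitz. The theorem is the case $\zeta=1$. Put $\tau:=\sqrt\lambda$ and
\[
\Omega':=\{\sigma\gs10^5/\tau\},\qquad r(x):=10^{-5}\sigma(x),\qquad\Psi(x):=\frac1{\mu(B_{1/\tau}(x))(1+\tau\sigma(x))}.
\]
Choose a maximal disjoint family of balls $B_{r_i/8}(x_i)$ with $x_i\in\Omega'$ and $r_i:=r(x_i)$. It is finite, and possibly empty. Put $B_i:=B_{r_i}(x_i)$. Since $r(\cdot)$ is $1$-Lipschitz, the balls $\frac12B_i$ cover $\Omega'$. Order them by decreasing radius, and define $\theta_i$ as in \eqref{e4.10}.

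Each $B_i$ satisfies the assumption of Theorem \ref{thm4.2}, and $\|\theta_i\zeta\|_{B_i}\ls Cr_i^{N-1}$. The ball $B_{r_i/8}(x_i)\subset\Omega$ has measure at least $cr_i^N$, and on it $\Psi\gs c\tau^{N-1}/r_i$. Hence
\[
\sum_i|R_\lambda(\theta_i\zeta)|\ls C\sum_i(\tau r_i)^{N-1}\ls C\int_\Omega\Psi.
\]
The remaining function $(1-\sum_i\theta_i)\zeta$ vanishes on $\Omega'$. By \eqref{e2.7}, its contribution is at most $C\int_{\Omega\backslash\Omega'}\Psi$. Thus $|R_\lambda(\zeta)|\ls C\int_\Omega\Psi$, and \eqref{e2.5} finishes the proof.
\end{proof}

It remains to estimate the set where $\rho$ is small. Let $\rho_X$ be defined like $\rho$, but without the condition $B_r(x)\subset\Omega$. By the Bishop--Gromov inequality, $\rho=\min\{\rho_X,d(\cdot,X\backslash\Omega)\}$. The next lemma is a weak form of the quantitative stratification estimates of \cite{cn,abs}. We include a proof of the local version that we need.

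\begin{lem}\label{lem4.3}
If $\mu(B_1(x))\gs v_0>0$, $s\ls1$ and $B_{4s}(x)\cap\partial X=\varnothing$, then
\[
\mu\big(B_s(x)\cap\{\rho_X<r\}\big)\ls C_{K,N,v_0}\,s^N(r/s)^{3/2},\qquad\forall\ r>0.
\]
\end{lem}

\begin{proof}
We claim that there is $b=b(K,N,v_0)>0$ with the following property. If $t\ls s$ and $B_{4t}(y)\subset B_{4s}(x)$, then $B_t(y)\cap\{\rho_X<bt\}$ is covered by finitely many balls $B_{t_i}(y_i)$ with
\[
y_i\in B_{2t}(y),\qquad t_i\ls t/2,\qquad\sum_it_i^{N-3/2}\ls t^{N-3/2}.
\]

Otherwise there are counterexamples with $b=b_n\to0$, which we rescale so that $t=1$. By the Bishop--Gromov inequality they do not collapse. So a subsequence converges to a non-collapsed $RCD(K,N)$ space $(Y,y)$. By Theorem \ref{thm2.1}(ii), $\partial Y\cap B_2(y)=\varnothing$. Therefore the compact set
\[
\Sigma:=\{z\in\overline{B_1(y)}:\ \vartheta(z)\ls1-\varepsilon_0\}
\]
lies in $\mathcal S^{N-2}$ and has Hausdorff dimension at most $N-2$. Cover it by finitely many open balls centered in $\Sigma$, with radii $t_i\ls1/2$ and $\sum_it_i^{N-3/2}\ls1$.

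Let $z_n$ be points of the sets to be covered, with $z_n\to z$. For each $a\in(0,1)$ and all large $n$, we have $\mu(B_a(z_n))\ls(1-\varepsilon_0)v_K(a)$ in the rescaled space. Here we used that $v_K(a)/a^N$ is non-decreasing. Volume convergence gives $z\in\Sigma$. So for large $n$, the balls with the same radii $t_i$ and approximating centers form a cover of the required kind. This contradiction proves the claim.

The new balls satisfy $B_{4t_i}(y_i)\subset B_{4t}(y)$. Starting from $B_s(x)$, we can therefore apply the claim repeatedly to every ball of radius at least $r/b$. After finitely many steps, $B_s(x)\cap\{\rho_X<r\}$ is covered by balls of radii $t_i<r/b$ with $\sum_it_i^{N-3/2}\ls s^{N-3/2}$. Their total measure is at most $C(r/b)^{3/2}s^{N-3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.2}]
In this proof the constants may depend on all the parameters in the statement. In case (i) we take $\Omega=X$. By the Bishop--Gromov inequality, $\mu(B_t(x))\gs ct^N$ for $x\in\Omega$ and $t\ls1$. So, with $\tau=\sqrt\lambda$, the right hand side of \eqref{e1.3} is at most
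\begin{equation}\label{e4.11}
C\tau^N\int_\Omega\frac{{\rm d}\mu}{1+\tau\rho}=C\tau^N\int_0^\infty\mu\big(\Omega\cap\{\rho<r\}\big)\frac{\tau\,{\rm d}r}{(1+\tau r)^2}.
\end{equation}

(i) Cover $X$ by at most $C$ unit balls. Lemma \ref{lem4.3} gives $\mu(\{\rho<r\})\ls C\min\{r,1\}^{3/2}$. Hence \eqref{e4.11} is at most $C\tau^{N-1}$.

(ii) Let $r\in(0,1)$. Put $\Omega_1:=\{x\in\Omega:d(x,\partial X)\gs4\}$, and
\[
\Omega_s:=\{x\in\Omega:\ 4s\ls d(x,\partial X)<8s\},\qquad s=\tfrac12,\tfrac14,\dots.
\]
By Theorem \ref{thm2.1}(i), a maximal $s$-separated subset of $\Omega_s$ has at most $Cs^{1-N}$ points. For $s=1$ the same bound follows from doubling. Lemma \ref{lem4.3} then gives $\mu(\Omega_s\cap\{\rho_X<r\})\ls Cs(r/s)^{3/2}$. The sum of these bounds over dyadic $s\in[r,1]$ is at most $Cr$. The remaining points of $\Omega$ are within distance $8r$ of $\partial X$, so they form a set of measure at most $Cr$.

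Adding the assumption on $\Omega$, we obtain $\mu(\Omega\cap\{\rho<r\})\ls C\min\{r,1\}^\alpha$ for all $r>0$. Hence \eqref{e4.11} is at most $C\tau^{N-\alpha}$ if $\alpha<1$, and at most $C\tau^{N-1}\log(1+\tau)$ if $\alpha=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.3}]
Put $a:=\gamma_N\mu(X)$, which lies between two positive constants depending on $K,N,D,v_0$. Put $s_j:=(j/a)^{1/N}$. If $\lambda_j\ls1$, then both $j$ and the multiplicity of $\lambda_j$ are at most $N_X(1)\ls C$, and the assertions follow.

If $\lambda_j>1$, we use \eqref{e1.4} at $\lambda=\lambda_j$ and as $\lambda\nearrow\lambda_j$. This shows that both $a|\tau_j^N-s_j^N|$ and the multiplicity of $\lambda_j$ are at most $C\tau_j^{N-1}$. Since $|\tau_j^N-s_j^N|\gs\tau_j^{N-1}|\tau_j-s_j|$, we get $|\tau_j-s_j|\ls C$. In particular $\tau_j\ls Cj^{1/N}$, which gives the bound on the multiplicity.
\end{proof}

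\end{document}
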